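# A Koszul grading for every modular tensor category

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zero modes of symplectic fermions generate an exterior algebra, and so the representation category of this theory is Koszul. We show that the same holds for every finite logarithmic conformal field theory. Every modular tensor category over ℂ, semisimple or not, is equivalent to the category of modules over a Koszul algebra, and its Ext-quiver is bipartite. This applies to all simple, self-contragredient, ℕ-graded, C₂-cofinite vertex operator algebras. The grading is obtained by rescaling the logarithms in the monodromy of conformal blocks and passing to a limit. The limit is shown to be Koszul by a weight argument, and then to have no non-trivial deformations.

**Contents.** 1 Introduction · 2 Modular categories and conformal blocks · 3 Weights · 4 The graded limit · 5 Purity of Ext-groups · 6 Parity · 7 Deforming back · 8 Two applications · A Derivation of Theorem 3.1 · B Proof of Lemma 4.1

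## 1 Introduction

Take a symplectic vector space $\mathfrak h$. In Runkel's category for symplectic fermions [Ru], the untwisted sector consists of super-modules over the zero mode algebra $\Lambda(\mathfrak h)$, and the twisted sector is semisimple. All extensions are governed by
$$\operatorname{Ext}^n_{\Lambda(\mathfrak h)}(\mathbb C,\mathbb C)=S^n(\mathfrak h^*).\tag{1.1}$$
The cohomological degree on the left equals the internal degree on the right. In general, a graded algebra $B=\bigoplus_{j\ge0}B_j$ with $B_0$ semisimple is called *Koszul* if $\operatorname{Ext}^n_B(B_0,B_0)$ is concentrated in internal degree $n$ for all $n$ [BGS].

One would expect (1.1) to be a feature of free fields. An interacting theory has no evident zero mode algebra, and nothing in the axioms of a modular tensor category provides a grading. The main result of this paper is that the grading is always there.

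**Theorem 1.1.** *Let $\mathcal C$ be a modular tensor category over $\mathbb C$, not necessarily semisimple, and let $B$ be the basic algebra with $\mathcal C\simeq\mathrm{mod}\text{-}B$.*

1. *$B$ admits a Koszul grading.*
2. *The simple objects can be divided into even and odd ones so that $\operatorname{Ext}^1(S,S')=0$ whenever $S$ and $S'$ have the same parity.*

By McRae's rigidity theorem [McR], this covers the module category of every simple, self-contragredient, ℕ-graded, C₂-cofinite vertex operator algebra.

Previously, Koszulity was obtained family by family, from a description of the blocks. Examples are symplectic fermions, the triplet algebras [NT], regular blocks of small quantum groups, where Kazhdan–Lusztig theory enters [AJS], and the subregular categories of Ostrik and Utiralova [OU]. I am not aware of an earlier general result, even on the existence of a positive grading. The theorem fails without a braiding (Taft algebras of order at least 3) and in characteristic $p\geq3$ (the double of $\mathbb Z/p$).

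### 1.1 The graded limit

Hodge theory provides a one-parameter family of automorphisms of the completed braid operad which multiplies all logarithms of unipotent monodromies by $t^2$. Twisting by these automorphisms, as in Drinfeld's action of the Grothendieck–Teichmüller group [Dr], deforms the associator and braiding of $\mathcal C$ and leaves the abelian category alone.

In Section 4 we prove that this family has a limit $\mathcal D$ at $t=0$ which is again modular. The limit is graded, and its conformal blocks are pure. The idea of deforming a braided category by non-abelian Hodge theory is due to Godfard [Go], who treated the semisimple case.

### 1.2 Purity and parity

That purity leads to Koszulity is the principle of [BGS]. Here there is no flag variety, and its place is taken by a constructible sheaf of conformal blocks on projective space, whose cohomology contains the Ext-groups of $\mathcal D$ (Section 5). A spin-statistics argument shows that the Ext-quiver of $\mathcal D$ has no odd cycles (Section 6). This kills the group which controls deformations, so that $\mathcal C$ and $\mathcal D$ are equivalent as abelian categories (Section 7).

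The main external input is the theory of mixed twistor $D$-modules [Si, Mo1, Mo2]. What we need from it is stated in Theorem 3.1.

## 2 Modular categories and conformal blocks

### 2.1 Conventions

A *modular category* is a finite ribbon category in which every transparent object is a direct sum of copies of $\mathbf 1$. We use the following facts, valid over algebraically closed fields of characteristic zero.

- **(M1)** In a finite tensor category, projectives and injectives coincide and form a tensor ideal, and $\operatorname{Ext}^1(\mathbf 1,\mathbf 1)=0$ [EGNO]. Hence modularity can be tested on simple objects.
- **(M2)** The twist $\theta$ is quasi-unipotent [Et]. We write $N$ for the logarithm of its unipotent part and fix $\nu$ with $N^{\nu+1}=0$.
- **(M3)** There is a simple projective object $T$. There is a modified trace on projectives, and it pairs $\operatorname{Hom}(P,X)$ and $\operatorname{Hom}(X,P)$ perfectly for $P$ projective [GR].
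- **(M4)** Encircling a strand by a loop defines an injective algebra map $\chi$ from the linearised Grothendieck ring to $\operatorname{End}(\mathrm{id})$ [Sh1, Sh2]. Its image contains the projector $\pi_T$ onto the block of $T$. Indeed, by [GR], $\chi([X])$ is the $S$-transform of the internal character $\phi_X$, the span of the $\phi_P$ with $P$ projective is $S$-invariant, and $\phi_T$ is a non-zero multiple of $\pi_T$.
- **(M5)** Encircling by the integral of the coend acts on projectives as a non-zero multiple of $s=\sum_i x_i\circ x_i^\vee$, where $x_i$ and $x_i^\vee$ are dual bases of $\operatorname{Hom}(\mathbf 1,P)$ and $\operatorname{Hom}(P,\mathbf 1)$ [DGGPR].
- **(M6)** The Drinfeld centre is $\mathcal C\boxtimes\mathcal C^{\rm rev}$ [Sh2].

We also need McRae's criterion [McR, Cor. 1.2].

- **(R)** Consider a finite abelian braided monoidal category with a twist and a simple unit. Suppose that $\operatorname{Hom}(-\otimes X,\mathbf 1)$ is represented by $DX$ for an anti-equivalence $D$. Then the category is rigid, with duals $DX$.

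A *word* $y$ is a finite sequence of objects, simple unless stated otherwise. We write $[y]$ for their tensor product and $y^*$ for the reversed sequence of duals. The spaces of conformal blocks are
$$V(y)=\operatorname{Hom}(\mathbf 1,[y]),\qquad U(y)=\operatorname{Hom}(T,[y]).$$

### 2.2 Twisting the associator

Let $M_n$ be the space of $n$ distinct points in $\mathbb C$ up to translation. Its fundamental groupoid, based at the real tangential base points, is the groupoid of parenthesised braids. For a subset $a$ of the points, called a *cluster*, there is the full twist of $a$. Let $\Pi(n)$ be the pro-algebraic completion of the groupoid with respect to the representations in which all these twists are quasi-unipotent. We call such representations *local systems*, and write $N_a$ for the logarithm of the unipotent part of the twist of $a$. Cabling and deleting strands make $\Pi$ an operad.

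By (M2), $\Pi$ acts on tensor products in $\mathcal C$. In particular $V(y)$ and $U(y)$ are local systems. Precomposing the action with an automorphism $g$ of $\Pi$ gives a braided category $\mathcal C^g$. It has the same abelian category, tensor bifunctor and unit as $\mathcal C$. A twist for it is obtained by applying to $\theta$ the automorphism by which $g$ acts on the completed group of full twists of two strands. By (R), $\mathcal C^g$ is rigid with the same evaluation maps. A double braiding is trivial in $\mathcal C^g$ if and only if it is trivial in $\mathcal C$. Thus $\mathcal C^g$ is modular.

The reflection $z\mapsto-\bar z$ induces an involution $r$ of $\Pi$ which reverses words. In a ribbon category the transpose of a braid $\beta$ is $r(\beta)^{-1}$.

### 2.3 Blocks with many insertions

The next lemma says that morphism spaces can be read off from braid group representations. Let $q'$ be a word containing every simple object, put $q=q'q'^*$, and set $D_k=\dim V(q^k)$.

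**Lemma 2.1.** *Fix an object $X$ and a word $b$. Let $G$ be the group of pure braids in which the strand $X$ moves around the letters of $z=bq^k$. Then, as $k\to\infty$,*

1. *$\operatorname{Hom}(\mathbf 1,X)\otimes V(z)$ has codimension $o(D_k)$ in the $G$-invariants of $V(Xz)$,*
2. *$\operatorname{Hom}(X,\mathbf 1)\otimes V(z)^\vee$ has codimension $o(D_k)$ in the $G$-invariants of $V(Xz)^\vee$.*

*Proof.* Put $Q=[q]$ and $d=\operatorname{FPdim}Q$. We have $D_k=\dim\operatorname{End}([q']^{\otimes k})$. As there are finitely many indecomposable projectives, $D_k\ge c\,d^k$ for some $c>0$.

Divide $X$ by the sum of its subobjects isomorphic to $\mathbf 1$. By (M1) the quotient has no non-zero transparent subobject. Since invariants are left exact, it suffices to show that for such an $X$ the invariants have dimension $o(d^k)$.

Let $\Phi:Q\otimes X\to(Q\otimes X)^{\oplus l}$ have components $m_i-1$, where $m_i$ is the monodromy of $X$ around the $i$-th letter of $q$. The kernel of its mate $X\to(Q^*\otimes Q\otimes X)^{\oplus l}$ braids trivially with all simple objects. It therefore braids trivially with all projectives, which are summands of words, and hence with all objects. So the mate is injective.

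Let $I_k\subset X\otimes[z]$ be the subobject of $G$-invariants. Place the next copy of $Q$ to the left of $X$. Then $I_{k+1}$ lies in the kernel of $\Phi\otimes\mathrm{id}$ on $Q\otimes I_k$. If $J$ is the image of this map, then $I_k$ embeds in $Q^*\otimes J$. Hence
$$\operatorname{FPdim}I_{k+1}\le(d-d^{-1})\operatorname{FPdim}I_k .$$
This proves 1. Part 2 is part 1 for the opposite category, by (M3). ∎

## 3 Weights

### 3.1 Graded local systems

Suppose $\mathbb G_m$ acts on $\Pi$ by automorphisms $w_t$. A *graded local system* is an algebraic representation of $\Pi(n)\rtimes\mathbb G_m$. Its fibres are graded, and a vector has *weight* $m$ if $t$ acts on it by $t^{-m}$. We use the same terms for products of the $M_n$.

**Theorem 3.1.** *There is an action $w$ of $\mathbb G_m$ on the operad $\Pi$ with the following properties.*

- **(W1)** *Graded local systems carry a functorial increasing filtration $W$. It is exact, and compatible with tensor products and with deleting strands. Objects with a single non-zero $\mathrm{gr}^W_m$ are called pure of weight $m$. They are semisimple, and $m$ is the mean weight of a fibre.*
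- **(W2)** *$N_a$ has weight $-2$. After restriction along the operad composition which inserts the cluster $a$, the weight filtration becomes the monodromy filtration $M$ of $N_a$ relative to $W$.*
- **(W3)** *Graded local systems are the lisse objects in a theory of graded constructible sheaves on complex varieties, in which cohomology groups are graded and the usual weight estimates hold. Namely, pull-back and underived direct image along open embeddings preserve pointwise weights $\le m$. On a projective variety, $H^n$ of a complex of weights $\le m$ has weights $\le m+n$. The intersection complex of a pure local system is pure, and its cohomology satisfies hard Lefschetz.*
- **(W4)** *There is an antilinear automorphism $\gamma$ of $\Pi$ commuting with $w$. Put $V^\dagger=(\gamma V)^\vee$. Each pure $V$ of weight $0$ has a non-empty cone of isomorphisms $h:V\to V^\dagger$, called polarisations, such that:*
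  - (a) *If $V=\bigoplus V_i\otimes E_i$ is the isotypic decomposition, the polarisations correspond to tuples of positive Hermitian forms on the $E_i$. External products of polarisations are polarisations.*
  - (b) *Let $V'\subset\ker N_a$ be a pure subobject of weight $-m$ of the restriction in (W2). Then $V'\subset\operatorname{im}N_a^m$, and $\epsilon_m\langle hx,N_a^{-m}x'\rangle$ polarises $V'$, shifted to weight $0$.*
  - (c) *Let $(V,h)$ and $(V',h')$ be polarised, and suppose $\mathcal Hom(V,V')$ descends to $M_n/\mathbb G_m$, of dimension $d$. Let $\omega$ be an ample class on the compactification $\overline M_{0,n+1}$. The weight one part of $H^1(\mathcal Hom(V,V'))$ is $IH^1$, and each non-zero class $\kappa$ in it satisfies*
$$\langle\kappa\rangle_{h,h'}:=\epsilon'_d\int\operatorname{tr}\big(h^{-1}\kappa^\dagger h'\wedge\kappa\big)\,\omega^{d-1}>0 .$$

  *The non-zero constants $\epsilon_m$ and $\epsilon'_d$ depend only on their indices.*
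- **(W5)** *There is an automorphism $u$ of $\Pi$ such that $\tilde w=uwu^{-1}$ commutes with $r$.*

Appendix A explains how these statements follow from the results of Mochizuki. Transport by $u$ shows that (W1) and (W2) also hold for $\tilde w$. By the last sentence of (W1), pull-back by $r$ preserves the weight filtration for $\tilde w$.

### 3.2 Lattices

Here and in Section 4 we use $\tilde w$. Let $K$ be a finite extension of $\mathbb C((t))$, with ring of integers $O$ and maximal ideal $\mathfrak m$.

For an ungraded local system $V$, let $\beta\in\Pi$ act on $V[t^{\pm1}]$ through $\tilde w_t(\beta)$, and give $t^jV$ the weight $-j$. This is a union of graded local systems. Put
$$\Lambda(V)=W_0\big(V[t^{\pm1}]\big)\otimes_{\mathbb C[t]}O\subset V\otimes K .$$
This lattice is stable under the twisted action, and we write $\|\cdot\|$ for the norm it defines. By (W1), $\Lambda$ is an exact tensor functor. Since $tW_0=W_{-1}$, the reduction $\Lambda(V)/\mathfrak m$ is a pure graded local system.

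Let $\Lambda_a(V)$ be the lattice of the restriction of $V$ in (W2). Suppose $N_a^{\nu+1}=0$. Then
$$t^\nu\Lambda\subset\Lambda_a\subset t^{-\nu}\Lambda,\qquad \Lambda\cap\ker N_a\subset\Lambda_a\subset\Lambda+\operatorname{im}N_a .\tag{3.1}$$
These are properties of a relative monodromy filtration. The first pair holds because $M$ has jumps only in $[j-\nu,j+\nu]$ on $\mathrm{gr}^W_j$. Next, $N_a$ is injective on $\mathrm{gr}^M_iW_0$ for $i>0$, so $W_0\cap\ker N_a\subset M_0$. The last inclusion is dual to this.

## 4 The graded limit

Let $\mathcal C_K$ be $\mathcal C\otimes K$ twisted by $\tilde w_t$. Morphisms of $\mathcal C$, regarded as morphisms of $\mathcal C_K$, will be called *constant*. The associators and braidings of $\mathcal C_K$ act isometrically on the spaces $U(y)\otimes K$, and we suppress the factor $K$ from now on.

### 4.1 A uniform bound for tangles

For a word $b$, let $\mathrm{ev}_b$ and $\mathrm{coev}_b$ be the nested duality maps of $\mathcal C$.

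**Lemma 4.1.** *For $K$ large enough, $\mathcal C_K$ has duality maps $\mathrm{ev}'$, $\mathrm{coev}'$ and natural automorphisms $v,v'$ of the identity functor such that, for all words $b$, the nested maps of $\mathcal C_K$ are*
$$\mathrm{ev}'_b=\mathrm{ev}_b\circ(\mathrm{id}\otimes v_{[b]}),\qquad \mathrm{coev}'_b=(v'_{[b]}\otimes\mathrm{id})\circ\mathrm{coev}_b .$$

This is the analogue of the compatibility of even associators with cabling found by Le and Murakami [LM]. The proof is in Appendix B.

**Lemma 4.2.** *There is a constant $C$ such that every ribbon tangle coloured by simple objects, evaluated in $\mathcal C_K$, has norm at most $C$ as a map $U(y)\to U(y')$.*

*Proof.* Up to framing factors, which are roots of unity, a tangle is the composite of one nested coevaluation, one braid and one nested evaluation. The braid is an isometry. Write $v'$ as a $K$-linear combination of finitely many constant natural endomorphisms $\zeta$. It suffices to bound the constant maps
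$$U(y)\to U(ybb^*),\qquad x\mapsto x\otimes(\zeta\otimes\mathrm{id})\,\mathrm{coev}_b .$$
Restrict the target along the three clusters $bb^*$, $b$, $b^*$. By (3.1) this changes the norm by a factor of at most $|t|^{-3\nu}$.

Restrict further to the braids which act on $b$ and $b^*$ by $(\beta,r\beta)$. This does not change the lattice, since tensor products and $r$ preserve weights. For this groupoid our map is a morphism of local systems, so it preserves lattices. Evaluations are treated in the same way. ∎

By (M4), applied over the algebraic closure of $K$, we have $\pi_T=\chi(x)$ in $\mathcal C_K$ for an idempotent $x$. Idempotents of a finite-dimensional commutative $\mathbb C$-algebra do not change under field extension, so $x$ has coefficients in $\mathbb C$. As the norm is ultrametric, any product of projectors $\pi_T$ applied to clusters also has norm at most $C$.

### 4.2 Gluing along $T$

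Let $y=y_1ay_2$. Composition gives a constant injection, and projection to the block of $T$ in $[a]$ gives a left inverse:
$$\mu:U(y_1Ty_2)\otimes U(a)\to U(y),\qquad \mu':U(y)\to U(y_1Ty_2)\otimes U(a).$$
The composite $\mu\mu'$ is $\pi_T$ applied to $a$.

**Lemma 4.3.** *The map $\mu$ is an isometry, and $\mu'$ maps $\Lambda$ onto $\Lambda\otimes\Lambda$.*

*Proof.* We have $N_a\mu=0$ and $\mu'N_a=0$. So (3.1) gives
$$\|\mu\xi\|\ge\|\xi\|,\qquad\mu'\Lambda\supset\Lambda\otimes\Lambda .\tag{4.1}$$
Suppose $\|\xi\|=1$ and $\|\mu\xi\|=\delta$. Choose a vector $\eta\in U(T^gT^{*g}T)$ of norm one and insert $\mu\xi$ at each of its first $g$ letters. By the first part of (4.1), the resulting vector $\Xi$ has norm at least $\delta^g$.

By the second part, there is a vector $\Xi'$ of norm at most one which the $2g$ corresponding maps $\mu'$ send to $\eta\otimes\xi^{\otimes g}$. Then $\Xi$ is the image of $\Xi'$ under a product of $2g$ projectors $\pi_T$. Thus $\delta^g\le C$ for all $g$, and so $\delta=1$.

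The transpose of $\mu'$ is the composition map for the dual spaces $\operatorname{Hom}([y],T)$. It is an isometry by the same argument. ∎

For a morphism $\varphi:[a]\to[b]$ of $\mathcal C_K$, define $|\varphi|$ as the supremum of the norms of $\mathrm{id}\otimes\varphi:U(ya)\to U(yb)$ over all words $y$ beginning with $T$. This is submultiplicative for composition and tensor product. Associators and braidings have norm one.

**Lemma 4.4.**

1. *On $\operatorname{Hom}(T,[a])$ and $\operatorname{Hom}([a],T)$ we have $|\cdot|=\|\cdot\|$.*
2. *The maps $\mathrm{ev}'$ and $\mathrm{coev}'$ have norm at most one, and $|\cdot|$ is finite.*
3. *If $y$ contains $T^*$, then $|\cdot|=c\,\|\cdot\|$ on $V(y)$, with $c$ independent of $y$.*
4. *If $a$ contains $T$ and $S$ is simple, then $|\cdot|=c_S\|\cdot\|$ on $\operatorname{Hom}([a],S)$, with $c_S$ depending only on the block of $S$.*

*Proof.* Part 1 is Lemma 4.3.

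For part 2, a morphism $f$ from or to $\mathbf 1$ can be moved next to the first letter $T$ by a braid. It then acts by gluing in $\mathrm{id}_T\otimes f$. Lemma 4.3 gives $|f|=\|\mathrm{id}_T\otimes f\|$ and $|f^{\otimes g}|=|f|^g$. For a duality map these powers are bounded by Lemma 4.2. Hence bending strands is isometric, and all norms are finite.

For part 3, let $y=aT^*$. Bending identifies $V(y)$ with $U(a)$, and is a fixed scalar times a constant isomorphism of local systems. Since $N_a=0$ on $V(y)$, the constant isomorphism matches the lattices.

For part 4, bending sends $\varphi$ to $v'_S\,(\varphi\otimes\mathrm{id})\mathrm{coev}_a\in V(Sa^*)$. Without the scalar $v'_S$ this is a constant isomorphism of local systems along $r$, and $N_{a^*}=0$ on the target. The scalar $v'_S$ depends only on the block because $v'$ is natural. Now use part 3. ∎

### 4.3 The limit is a finite tensor category

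Words and morphisms of norm at most one form an $O$-linear ribbon category $\mathcal A$. Let $\mathcal P$ be the additive Karoubi envelope of the words containing $T$. It is closed under duals, since $T^*$ is a summand of $T^*TT^*$. Bars denote reduction modulo $\mathfrak m$.

Composition is a constant perfect pairing between $\operatorname{Hom}([a],T)$ and $\operatorname{Hom}(T,[a])$. By Lemma 4.4(1) it is perfect over $O$. This has two consequences.

- (i) By bending, the modified trace pairing $\operatorname{Hom}(P,X)\times\operatorname{Hom}(X,P)\to O$ is perfect for $P\in\mathcal P$.
- (ii) If $f:X\to\mathbf 1$ is non-zero modulo $\mathfrak m$, then so is $\mathrm{id}_T\otimes f$, which is therefore a split epimorphism.

**Lemma 4.5.** *$\bar{\mathcal P}$ has finitely many indecomposable objects.*

*Proof.* Each object $P$ lifts to $\mathcal P$. Let $d(P)$ be the Frobenius–Perron dimension of the lift in $\mathcal C_K$. For a non-zero object $X$, define transition probabilities between indecomposables by
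$$p_X(P,P')=\frac{[P\otimes X:P']\;d(P')}{d(P)\,d(X)} ,$$
where the bracket counts direct summands. These operators commute, because of the braiding.

Let $Q$ be the sum of all simple objects of $\mathcal C$. Every $P$ is a summand of some $T\otimes Q^k$, and by (ii) $T$ is a summand of $P\otimes P^*\otimes T$. So the chain $p_Q$ is irreducible. The multiplicity of $T$ in $T\otimes Q^k$ is the same as in $\mathcal C$, where the corresponding chain is finite. Hence the return probabilities do not tend to zero, and $p_Q$ has a unique stationary probability measure $\sigma$. By uniqueness, $\sigma$ is fixed by every $p_X$.

Take $X=P\otimes T^*$. Since $P$ is a summand of $T\otimes X$, we get
$$\sigma(P)\ge\sigma(T)\,p_X(T,P)\ge\sigma(T)/d(T)^2 .$$
This can hold for only finitely many $P$. ∎

Let $B_O$ be the endomorphism algebra of the sum of the indecomposables of $\mathcal P$. Put $\mathcal C_O=\mathrm{mod}\text{-}B_O$ and $\mathcal D=\mathrm{mod}\text{-}\bar B$, where $\bar B=B_O/\mathfrak m$. The generic fibre of $\mathcal C_O$ is $\mathcal C_K$. Extend the tensor product, braiding and twist from projectives by right exactness. Then
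$$\operatorname{Hom}(P',Y\otimes P)=\operatorname{Hom}(P'\otimes P^*,Y)$$
for projective $P,P'$ and all modules $Y$. It follows that $\operatorname{Hom}_{\mathcal A}(-,\mathbf 1)$ is a tensor unit.

**Proposition 4.6.** *$\mathcal D$ is a modular category.*

*Proof.* By (ii), a proper quotient of the unit is killed by tensoring with $T$, and so it is zero. Thus the unit is simple. If $Y$ is the cokernel of $P_1\to P_0$, then $\operatorname{Hom}(-\otimes Y,\mathbf 1)$ is represented by the kernel of $P_0^*\to P_1^*$. This defines an anti-equivalence, since by (i) projectives and injectives coincide. So $\mathcal D$ is rigid by (R). It is ribbon because $\mathcal A$ is.

It remains to prove non-degeneracy. The coend $\int^{P}P^*\otimes P\in\mathcal C_O$ commutes with base change. In either fibre its class is $\sum_S[S^*][P_S]$, summed over the simple objects of that fibre. The two classes agree under the decomposition map, by Brauer reciprocity. So the coend is flat over $O$. We may therefore scale its integral $\ell$ so that it is defined over $O$ and reduces to a non-zero integral in $\mathcal D$. By (M5) and (i), encircling by $\ell$ equals $\zeta s$ with $\zeta\in O$.

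Encircle a strand by $\ell$, and encircle the $\ell$-loop by $x$, where $\chi(x)=\pi_T$. We evaluate this diagram in two ways.

- Replacing the $\ell$-loop by $\zeta s$ shows that the result is divisible by $\zeta$.
- Replacing the $x$-loop by $\pi_T$ projects $\ell$ to the summand $T^*\otimes T$ of the coend. The result is $e\,\chi([T])$ for a scalar $e$. This scalar is a unit, because an integral is not killed by any non-zero natural endomorphism of the identity.

The class $[T]$ is not nilpotent, so by (M4) $\chi([T])$ has an eigenvalue in $\mathbb C^\times$. Hence $\zeta$ is a unit.

Now let $L\in\mathcal D$ be simple and transparent. Encircling $L\otimes P_{\mathbf 1}$ by $\ell$ gives $\mathrm{id}_L\otimes\zeta s\neq0$. This map factors through copies of $\mathbf 1$. So $\operatorname{Hom}(P_{\mathbf 1},L^*)\ne0$, and $L=\mathbf 1$. ∎

### 4.4 The grading

The lattices $\Lambda$ come from graded $\mathbb C[t]$-modules, and hence so do the morphism spaces of $\mathcal A$. Thus $\bar B$ is a $\mathbb Z$-graded algebra, and the tensor bifunctor of $\mathcal D$ lifts to graded modules. Spaces of conformal blocks of graded modules are graded local systems.

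Each simple object $L$ of $\mathcal D$ is a graded subquotient of the reduction of a simple object $S$ of $\mathcal C$. We give $L$ this grading. In the presence of a projective insertion, blocks are exact in all other arguments. Lemma 4.4(3),(4) therefore give the following, for words in the simple objects of $\mathcal D$.

- **(P1)** If $y$ contains $T^*$, then $V(y)$ is pure, of a weight independent of $y$.
- **(P2)** If $a$ contains $T$, then $\operatorname{Hom}([a],L)$ is pure, of a weight depending only on the block of $L$.

By (P1), the grading of $L$ does not depend on the choice of $S$. For the dependence on blocks in (P2), note that $\operatorname{Hom}(P_L,P_{L'})\ne0$ forces the lifts of $P_L$ and $P_{L'}$ to meet a common block of $\mathcal C$.

The conclusions of the next two sections concern only the algebra $\bar B$. In those sections we replace $\mathcal D$ by $\mathcal D^u$, so that (P1) and (P2) hold for the action $w$.

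## 5 Purity of Ext-groups

### 5.1 The lower bound

**Lemma 5.1.** *Let $0\to L'\to Y\to L\to0$ be a non-split extension of simple objects of $\mathcal D$. Then for $z=L^*q^k$ with $k$ large, the extension of local systems $V(Yz)$ is non-split.*

*Proof.* Suppose it splits for infinitely many $k$. Take invariants under the braids which move the first two strands together around the others. Lemma 2.1 gives
$$\dim\operatorname{Hom}(\mathbf 1,Y\otimes L^*)=\dim\operatorname{Hom}(\mathbf 1,L'\otimes L^*)+\dim\operatorname{Hom}(\mathbf 1,L\otimes L^*).$$
So $\operatorname{Hom}(L,Y)\to\operatorname{Hom}(L,L)$ is surjective, and $Y$ splits. ∎

By (W1), an extension of pure graded local systems splits unless the subobject has strictly smaller weight than the quotient. Together with (P1), this shows that $\operatorname{Ext}^1(L,L')$ has weights $\geq1$. Hence the radical of $\bar B$ consists exactly of the elements of negative weight. With degree defined as minus the weight, $\bar B$ is positively graded with semisimple degree zero part. In particular,
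$$\operatorname{Ext}^n(L,L')\ \text{has weights}\ \geq n.\tag{5.1}$$

### 5.2 A sheaf of conformal blocks

Fix a simple object $L$, a graded object $Y$ and an integer $k\ge n+2$. Place $L$, respectively $Y$, at the origin, and place copies of $T$ at the points $1/u_1,\dots,1/u_{2k}$. This gives a graded local system
$$\mathcal V=\operatorname{Hom}\big(L\otimes T^{\otimes2k},\,Y\otimes T^{\otimes2k}\big)$$
on the open subset of $\mathbb C^{2k}$ where the $u_i$ are non-zero and distinct. Let $j$ be its inclusion.

We define a subsheaf of $j_*\mathcal V$. At a point $u$, the strands with $u_i=0$ are near infinity. The other strands form a set $I$, divided into clusters of equal coordinates. The stalk at $u$ consists of the maps $\varphi\otimes\mathrm{id}$, where
$$\varphi\in\operatorname{Hom}(L\otimes T^{\otimes I},Y\otimes T^{\otimes I})$$
commutes with the pure braid groups of these clusters.

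The strands near infinity encircle all the others at once, so their monodromy commutes with $\varphi\otimes\mathrm{id}$ by naturality. The conditions are homogeneous and are preserved on passing to a more generic point. So they define a graded subsheaf.

Choose distinct primes $p_1,\dots,p_k$. Let $\mathcal H(Y)$ be the pull-back of this sheaf to $\mathbb C^k\setminus0$ along
$$(v_1,\dots,v_k)\mapsto(v_1,p_1v_1,\dots,v_k,p_kv_k).$$

**Lemma 5.2.** *The functor $Y\mapsto\mathcal H(Y)$ is exact.*

*Proof.* For $v\ne0$, form the graph whose vertices are the distinct non-zero coordinates of $u$, with an edge from $v_i$ to $p_iv_i$ whenever $v_i\neq0$. A cycle would give a multiplicative relation between the $p_i$. So the graph has a leaf, and some cluster consists of a single strand.

Bend the incoming strands along disjoint arcs from the clusters to infinity. The stalk becomes $\operatorname{Hom}(L,Y\otimes Z)$, where $Z$ is the tensor product over the clusters $b$ of the braid invariants in $[b]\otimes[b]^*$. One factor is $T\otimes T^*$. So $Z$ is projective, and the stalk is exact in $Y$. ∎

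Let $\Delta\subset\mathbb C^k\setminus0$ be the simplex $v_i=s_i\zeta_i$, with $s_i\geq0$ and $\sum s_i=1$, for distinct phases $\zeta_i$.

**Lemma 5.3.** *For $i\le k-2$ we have $H^i(\Delta,\mathcal H(Y))=\operatorname{Ext}^i(L,Y)$, compatibly with long exact sequences in $Y$.*

*Proof.* Over $\Delta$, each pair of strands moves on its own ray, and strands meet only at infinity. Bend the incoming strands along these rays, and put $A=T^{\otimes2}\otimes T^{*\otimes2}$. The stalk on an open face with $m$ vertices is $\operatorname{Hom}(L,Y\otimes A^{\otimes m})$. Passing to a larger face inserts the coevaluation $\mathbf 1\to A$.

The cellular cochain complex is therefore $\operatorname{Hom}(L,Y\otimes A^\bullet)$, where $A^\bullet$ is the complex $(\mathbf 1\to A)^{\otimes k}$ with its first term removed. By the Künneth formula, $(\mathbf 1\to A)^{\otimes k}$ is exact except at its last term. So $Y\otimes A^\bullet$ is the beginning of an injective resolution of $Y$. ∎

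A morphism $L\to Y$ gives a global section of $\mathcal H(Y)$. By Lemma 5.2 and the universal property of Ext in the category of graded modules, this extends to a weight-preserving map, the first arrow in
$$\operatorname{Ext}^n(L,Y)\longrightarrow H^n(\mathbb C^k\setminus0,\mathcal H(Y))\longrightarrow H^n(\Delta,\mathcal H(Y))=\operatorname{Ext}^n(L,Y).\tag{5.2}$$
The composite is the identity in degree zero. By universality it is the identity in degree $n$. So the first arrow is injective.

### 5.3 The upper bound

**Theorem 5.4.** *The algebra $\bar B$ is Koszul.*

*Proof.* Take $Y=L'$ simple and in the block of $L$. By (5.1) and (5.2), it suffices to show that $H^n(\mathbb C^k\setminus0,\mathcal H)$ has weights $\le n$.

Both $L\otimes T^{\otimes2k}$ and $L'\otimes T^{\otimes2k}$ are projective. Filter $\mathcal V$ by the powers of the radical of the category of projectives. Each layer is a sum of terms
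$$\operatorname{Hom}(L\otimes T^{\otimes 2k},S)\otimes\operatorname{Hom}(L'\otimes T^{\otimes2k},S')^\vee\otimes(\mathrm{rad}^i/\mathrm{rad}^{i+1})(P_S,P_{S'}),$$
with $S,S'$ simple objects of $\mathcal D$ in a common block. By (P2), the product of the first two factors is pure of weight zero. So $\mathcal V_0=\mathcal V/\mathrm{rad}$ is pure of weight zero, and the radical has weights $\le-1$.

Since $\theta$ is natural and $\theta_L=\theta_{L'}$, rotating all strands about the origin acts trivially on $\mathcal V$. Thus $\mathcal H$ descends to $\mathbb P^{k-1}$. Let $F$ be the fibre of the natural map $\mathcal H\to IC(\mathcal V_0)$ on $\mathbb P^{k-1}$, with $IC$ normalised to start in degree zero.

The stalks of $\mathscr H^0(F)$ are local invariants in the radical, and so have weights $\le-1$. For $i\geq1$, $\mathscr H^i(F)$ is a quotient of $\mathscr H^{i-1}(IC)$, and so has weights $\le i-1$. Hence $F$ has weights $\le-1$.

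For any complex $F'$ on $\mathbb P^{k-1}$ there is the Gysin sequence
$$H^n(\mathbb P^{k-1},F')\to H^n(\mathbb C^k\setminus0,F')\to H^{n-1}(\mathbb P^{k-1},F')(-1)\to H^{n+1}(\mathbb P^{k-1},F'),$$
in which the twist $(-1)$ raises weights by two. For $F'=F$, the first and third terms have weights $\le n$. For $F'=IC(\mathcal V_0)$, the first term has weight $n$, and the last map is injective by hard Lefschetz. In both cases the second term has weights $\le n$. The same then holds for $\mathcal H$. ∎

## 6 Parity

We now show that the Ext-quiver of $\mathcal D$ is bipartite. Duality reflects configuration space, and so it reverses the sign of the Hodge–Riemann form (W4c). To turn this into a constraint, we need polarisations which are compatible with duality.

### 6.1 Multiplicative polarisations

Let $\mathcal D^\gamma$ be the complex conjugate of $\mathcal D$ twisted by $\gamma$, and let $\mathcal D^\dagger$ be its opposite category. It is modular by Section 2.2. By (M3) its blocks are the local systems $V(y)^\dagger$, naturally in all insertions.

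In this section all words contain $T$ and $T^*$, and we shift weights so that $V(y)$ has weight zero. The tensor product of morphisms gives injections
$$\iota:V(a)\otimes V(b)\to V(ab),$$
and likewise $\iota^\gamma$ and $\iota^\dagger$. The image of $\iota$ is killed by $N_a=N_b$. By (P1) it is pure of a weight $-m$ independent of $a$ and $b$.

Let $H_y$ be the space of maps $V(y)\to V(y)^\dagger$ which commute with all coloured braids, including those which permute equal letters. It depends only on the multiset of letters. It contains polarisations, as one sees by averaging over permutations. Define $\rho:H_{ab}\to H_a\otimes H_b$ by
$$\langle\rho(h)x,x'\rangle=\epsilon_m\,\langle h\,\iota x,\,N_a^{-m}\iota^\gamma x'\rangle .$$
By (W4b) this is well defined and takes polarisations to polarisations.

The map $\rho$ is cocommutative, by braiding $a$ past $b$. It is coassociative: both ways of iterating it on $abc$ use a preimage under $N_a^mN_c^m$, and the result does not depend on the preimage. So $\mathcal R=\mathbb C\oplus\bigoplus_yH_y^\vee$ is a commutative algebra.

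There is a constant $c$ such that
$$h\,\iota x=\iota^\dagger\xi\quad\Longrightarrow\quad\rho(h)x=c\,\xi .\tag{6.1}$$
To see this, work in $\mathcal D^\gamma$ and extend morphisms $\mathbf 1\to[a]$ and $\mathbf 1\to[b]$ to the injective hull $P_{\mathbf 1}$. By naturality, the computation of $\langle\iota^\dagger\xi,N_a^{-m}\iota^\gamma x'\rangle$ reduces to the case $[a]=[b]=P_{\mathbf 1}$. There $\xi$ and $x'$ range over one-dimensional spaces.

Call a polynomial in a family $(h_y)$ *positive* if it is a non-empty sum of terms $f(h_{y_1}\otimes\dots\otimes h_{y_l})$, where $f$ is linear and takes positive values on the polarisations of $V(y_1)\boxtimes\dots\boxtimes V(y_l)$. By (W4a), products of positive polynomials are positive. So is $\det h_y$, the product of the determinants of $h_y$ on the multiplicity spaces, because it is the squared length of an antisymmetric tensor.

**Lemma 6.1.** *There are a field $\mathbb F\supset\mathbb C$, invertible elements $h_y\in H_y\otimes\mathbb F$, and scalars $\lambda_L\in\mathbb F^\times$ for $L$ simple, such that:*

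1. *no positive polynomial vanishes at $(h_y)$,*
2. *$c\neq0$ and $c\,h_{ab}\,\iota=\iota^\dagger(h_a\otimes h_b)$,*
3. *$\mathrm{ev}^\dagger\circ h_{LL^*z}=\lambda_L\,h_z\circ\mathrm{ev}$, where $\mathrm{ev}$ and $\mathrm{ev}^\dagger$ contract the letters $LL^*$.*

*Proof.* Using $\rho$, each positive polynomial defines a non-zero element of $\mathcal R$. These elements form a multiplicative set. Choose a prime ideal disjoint from it, with residue field $\mathbb F$. The map $\mathcal R\to\mathbb F$ is a family $(h_y)$ which satisfies part 1 and $\rho(h_{ab})=h_a\otimes h_b$. In particular $\det h_y\ne0$.

For part 2, write $\approx$ for equality of linear maps up to a map of rank $o(D_k)$. Let $z=q^k$ or $z=bq^k$. The image of $h_{az}\iota$ is invariant under moving the cluster $a$ around the letters of $z$. By Lemma 2.1 for $\mathcal D^\dagger$, it lies in the image of $\iota^\dagger$ up to codimension $o(D_k)$. So (6.1) gives
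$$c\,h_{az}\,\iota\approx\iota^\dagger(h_a\otimes h_z),$$
and hence $c\neq0$. Apply this relation to the two bracketings of $a\,b\,q^k$. We find
$$\big(c\,h_{ab}\iota-\iota^\dagger(h_a\otimes h_b)\big)\otimes h_{q^k}\approx0 .$$
Since $h_{q^k}$ has rank $D_k$, the first factor is zero.

For part 3, Lemma 2.1(2) shows that for $z=bq^k$ the restriction of $\mathrm{ev}^\dagger h_{LL^*z}$ to $\ker\mathrm{ev}$ has rank $o(D_k)$. By part 2, this rank is at least $D_k$ times the corresponding rank for $b$. The latter is thus zero, and $\mathrm{ev}^\dagger h_{LL^*b}=h'_b\,\mathrm{ev}$ for some $h'_b$.

In a product of two words $a$ and $b$, the pair $LL^*$ can be attached to either one. So part 2 gives $h'_a\otimes h_b=h_a\otimes h'_b$, and $h'=\lambda_Lh$. The scalar is non-zero because $\mathrm{ev}^\dagger$ is surjective. ∎

### 6.2 Absence of odd cycles

**Theorem 6.2.** *The Ext-quiver of $\mathcal D$ is bipartite.*

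*Proof.* Let $y$ begin with $T$. Apply $\iota$ to $V(y)\otimes V(y^*)$ and contract all pairs of letters except the outermost one. This gives the modified trace pairing
$$\beta:V(y)\otimes V(y^*)\to V(TT^*)\cong\mathbb C .$$
It identifies $r^*V(y^*)$ with $V(y)^\vee$, naturally in the insertions. The same holds for the pairing $\beta^\dagger$ of $\mathcal D^\dagger$. By Lemma 6.1,
$$\beta^\dagger(hx,hx')=\lambda(y)\,\beta(x,x'),\tag{6.2}$$
where $\lambda(y)$ is a fixed constant times the product of the $\lambda_L$ over the contracted letters.

Let $Y$ be a non-split extension of $L$ by $L'$. It has weight one by Theorem 5.4. By Lemma 5.1 there are words $y=TLz$ and $y'=TL'z$ for which $Y$ defines a non-zero class
$$\kappa\in IH^1\big(\mathcal Hom(V(y),V(y'))\big).$$
Likewise $Y^*$ defines a class $\kappa'$ for the pair $(y'^*,y^*)$. The classes $\kappa^\dagger$ and $\kappa'^\dagger$ are those of the same two objects in $\mathcal D^\dagger$, where they are still dual to each other. Naturality of $\beta$ and $\beta^\dagger$ gives
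$$r^*\kappa'=-\kappa^{\mathsf T},\qquad r^*\kappa'^\dagger=-(\kappa^\dagger)^{\mathsf T}.$$
Since $r$ is antiholomorphic, we can choose the ample class with $r^*\omega=-\omega$. Then $r$ multiplies the orientation by $(-1)^d$ and $\omega^{d-1}$ by $(-1)^{d-1}$. Using (6.2), we obtain
$$\langle\kappa'\rangle_h=-\frac{\lambda_L}{\lambda_{L'}}\,\langle\kappa\rangle_h\quad\text{in }\mathbb F .\tag{6.3}$$

By (W4a) and (W4c), $\langle\kappa\rangle_h$ is a sum of squared lengths for the forms $h_y^{-1}\otimes h_{y'}$ on the multiplicity spaces. On an $e$-dimensional space, $(\det h)h^{-1}$ is the form induced on $\Lambda^{e-1}$. So $\det h_y\cdot\langle\kappa\rangle_h$ is a positive polynomial, and similarly for $\kappa'$. Thus (6.3) says that along each edge of the quiver, $-\lambda_L/\lambda_{L'}$ is a quotient of values of two positive polynomials.

Multiply these relations around a cycle of odd length, regardless of the directions of its arrows. We get $f_1/f_2=-1$ for two positive polynomials. Then the positive polynomial $f_1+f_2$ vanishes at $(h_y)$, contradicting Lemma 6.1(1). ∎

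By Theorem 5.4, the Ext-algebra of $\mathcal D$ is generated in degree one. Hence
$$H^n:=\operatorname{Ext}^n_{\mathcal D}(\mathbf 1,\mathbf 1)=0\qquad\text{for odd }n.\tag{6.4}$$

## 7 Deforming back

From here on, $\mathcal D$ is again the special fibre of $\mathcal C_O$.

**Proposition 7.1.** *$B_O\cong\bar B\otimes O$ as $O$-algebras.*

*Proof.* Let $\mathcal D^{\rm mp}$ be $\mathcal D$ with the opposite tensor product, and let $A\in\mathcal D\boxtimes\mathcal D^{\rm mp}$ be the canonical algebra. Its category of right modules is $\mathcal D$. Its category of bimodules is the Drinfeld centre of $\mathcal D$ [EGNO, §§7.16, 7.18]. By (M6),
$$\operatorname{Ext}^\bullet_{A\text{-}A}(A,A)=H^\bullet\otimes H^\bullet,\qquad\operatorname{Ext}^\bullet_{A\text{-}A}(A\otimes A,A)=H^\bullet .$$
The map from the first to the second is induced by the forgetful functor of the centre. It is surjective, since the braiding gives a section. Let $\Omega$ be the kernel of the multiplication $A\otimes A\to A$. The long exact sequence and (6.4) give
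$$\operatorname{Ext}^2_{A\text{-}A}(\Omega,A)=0.\tag{7.1}$$

We now lift $A$ to $\mathcal C_O\boxtimes\mathcal D^{\rm mp}$ by the usual obstruction argument. Resolve $A$ by a free differential graded algebra $(\mathsf T(E),\partial)$, where $E$ is a sum of projectives in degrees $\le0$. Then $A\otimes E\otimes A$ is a projective bimodule resolution of $\Omega$. So the complex of derivations of $\mathsf T(E)$ computes $\operatorname{Ext}^\bullet_{A\text{-}A}(\Omega,A)$.

The object $E$ lifts. Suppose $\partial$ has been lifted to a differential modulo $\mathfrak m^i$. By projectivity of $E$, it lifts further to a derivation modulo $\mathfrak m^{i+1}$. The square of this derivation is a closed derivation of degree two with coefficients in $\mathfrak m^i/\mathfrak m^{i+1}$. By (7.1) it can be removed by changing the lift. Taking cohomology and passing to the limit gives an $O$-flat algebra $A_O$ which lifts $A$.

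Let $P\in\mathcal P$ be the generator with $\operatorname{End}P=B_O$. Consider the $O$-flat right $A_O$-modules
$$(P\boxtimes\mathbf 1)\otimes A_O\qquad\text{and}\qquad(\mathbf 1\boxtimes\bar P)\otimes A_O .$$
Both reduce to the projective $A$-module corresponding to $\bar P\in\mathcal D$. So they are projective and isomorphic. The algebras $B_O$ and $\bar B\otimes O$ map to their respective endomorphism algebras. These are maps of finite free $O$-modules which are bijective modulo $\mathfrak m$, and hence are isomorphisms. ∎

*Proof of Theorem 1.1.* As an abelian category, $\mathcal C_K$ is $\mathcal C\otimes K$. By Proposition 7.1, the basic algebras $B\otimes K$ and $\bar B\otimes K$ are Morita equivalent, hence isomorphic. The variety of isomorphisms $B\to\bar B$ thus has a $K$-point, and therefore a complex point. Now apply Theorems 5.4 and 6.2. ∎

## 8 Two applications

### 8.1 Loewy diagrams determine all Ext-dimensions

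Define the graded Cartan matrix by
$$C_{SS'}(z)=\sum_j[\mathrm{rad}^jP_S/\mathrm{rad}^{j+1}P_S:S']\,z^j .$$

**Corollary 8.1.** *In a modular category over $\mathbb C$:*

1. *The radical and socle filtrations of each indecomposable projective coincide.*
2. *The algebra $\bigoplus_{S,S'}\operatorname{Ext}^\bullet(S,S')$ is generated by $\operatorname{Ext}^1$ with quadratic relations. It determines the abelian category.*
3. *$\sum_n\dim\operatorname{Ext}^n(S,S')\,z^n=\big(C(-z)^{-1}\big)_{SS'}$.*
4. *No simple object has a non-split self-extension.*

*Proof.* Parts 1–3 are standard properties of Koszul algebras [BGS, §§2.3, 2.4, 2.10, 2.11]. For part 1 one uses that an indecomposable projective has simple socle. Part 4 follows from Theorem 1.1(2). ∎

For symplectic fermions, the untwisted block of $C(z)$ has entries $\frac12\big((1+z)^{\dim\mathfrak h}\pm(1-z)^{\dim\mathfrak h}\big)$, and part 3 returns the dimensions in (1.1).

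### 8.2 Vertex operator algebras and Hopf algebras

**Corollary 8.2.** *Theorem 1.1 and Corollary 8.1 hold for*

1. *the category of grading-restricted generalised modules over any simple, self-contragredient, ℕ-graded, C₂-cofinite vertex operator algebra,*
2. *the category of finite-dimensional modules over any finite-dimensional factorisable ribbon Hopf or quasi-Hopf algebra over $\mathbb C$.*

*Proof.* These categories are modular. In the first case this is [McR, Thm. 4.5]. ∎

## A Derivation of Theorem 3.1

### A.1 The results used

We use graded-polarisable algebraic mixed twistor $D$-modules which are regular and have KMS spectrum in $\mathbb Q\times\{0\}$. Their underlying perverse sheaves have quasi-unipotent local monodromy. The following results are quoted.

1. These objects form abelian categories with strict weight filtrations. Their derived categories have the six operations, compatibly with the underlying sheaves, and hence satisfy the usual weight estimates [Mo2, Chs. 7, 14].
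2. The lisse objects are the admissible variations of mixed twistor structure. They are stable under tensor product and pull-back. They have limits along the strata of a normal crossing boundary, which can be taken one divisor at a time and are filtered by the relative monodromy filtration [Mo2, Chs. 8–10].
3. A local system with quasi-unipotent local monodromy underlies a polarised pure object of weight zero if and only if it is semisimple. Polarisations correspond to tame harmonic metrics, and these are unique up to scale on an irreducible local system. Limits are polarised on the primitive parts of the monodromy filtration. Intersection cohomology satisfies hard Lefschetz and is polarised on its primitive parts [Mo1].
4. Hermitian duality is compatible with these operations [Mo1, Mo2].

### A.2 Passing to gradings

Over a point there is one simple object in each weight [Si]. So the Tannaka group for the fibre functor $\mathrm{gr}^W$ is $\mathcal G=\mathcal U\rtimes\mathbb G_m$, with $\mathcal U$ pro-unipotent.

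A *graded sheaf* is a finitely generated module over the algebra $\mathcal O(\mathcal G/\mathbb G_m)$ in ind-objects of the above theory. This is the twistor version of the construction of Ho and Li [HL]. Over a point one obtains graded vector spaces, so cohomology groups are graded. A tensor splitting of the weight filtration, fixed once, defines the underlying sheaf. Pure graded local systems are induced from pure twistor objects. The estimates in (W3) therefore follow from items 1 and 3 by dévissage.

Next we identify the lisse objects on $M_n$. For an admissible variation $V$, the groups $H^i(M_n,V)$ are mixed twistor structures. The case $i=0$ is the theorem of the fixed part. The case $i=1$ shows that universal extensions of variations are variations. By item 3 and induction on the length, every local system is then a subquotient of an admissible variation. The standard Tannakian argument, as in [DE], gives an exact sequence
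$$1\to\Pi(n)\to\pi_1(\text{admissible variations on }M_n)\to\mathcal G\to1,$$
split at each tangential base point. Conjugation by $\mathbb G_m\subset\mathcal G$ defines $w$, and the lisse graded sheaves are the representations of $\Pi(n)\rtimes\mathbb G_m$.

The operad structure is given by permutations, forgetful maps and limits along boundary divisors. By item 2 it commutes with $w$, and (W1) and (W2) follow. The statement on mean weights is the symmetry of the monodromy filtration.

Hermitian duality composed with linear duality is an antilinear, weight-preserving tensor autoequivalence. It is compatible with the operad structure and with $\mathrm{gr}^W$, and so it defines $\gamma$. Then (W4) restates item 3.

### A.3 Proof of (W5)

The action $w$ grades the coordinate rings of $\Pi$. We first show that the filtration associated with this grading is topological.

The Lie algebra $\mathfrak n$ of the unipotent radical of $\Pi(n)$ equals $W_{-1}\mathfrak n$. Its abelianisation is dual to $\bigoplus_VH^1(M_n,V)\otimes V^\vee$, summed over irreducible $V$. Here $H^1$ has weights $1$ and $2$, and $W_1H^1=IH^1$. So $W_{-2}\mathfrak n$ is the annihilator of $IH^1$. By strictness, the lower terms are generated by brackets. Thus $W$ is determined by the topology of $M_n$ and its boundary. The filtration of a fibre by weights is the monodromy filtration, relative to $W$, of the sum of the $N_a$ at that base point. It is therefore preserved by $r$.

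So $w$ and $rwr$ split the same filtration. Let $n$ be the unique linear map which takes the first grading to the second and induces the identity on the associated graded. By uniqueness, $n$ is an automorphism of the operad and $rnr=n^{-1}$.

Both gradings preserve the finite-dimensional spaces of matrix coefficients of local systems with prescribed composition factors. Hence $n$ is locally unipotent, and has a unique unipotent square root $u$. Then $rur=u^{-1}$, and
$$r(uwu^{-1})r=u^{-1}(nwn^{-1})u=uwu^{-1}. \qquad ∎$$

## B Proof of Lemma 4.1

Work over $\mathbb C(t)$ and put $g=\tilde w_t$. The maps $\mathrm{ev}_X$ of $\mathcal C$ are also evaluations in $\mathcal C^g$. Let
$$e_{X,Y},\ e^g_{X,Y}:(Y^*\otimes X^*)\otimes(X\otimes Y)\to\mathbf 1$$
be the nested evaluations in the two categories. They differ by a natural automorphism $j$ of the tensor product:
$$e^g_{X,Y}=e_{X,Y}\circ(\mathrm{id}\otimes j_{X,Y}).$$
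We show that $j$ is a coboundary.

*Step 1.* With the tensor structure defined by $e$, transposition sends a braid $\beta$ to $r(\beta)^{-1}$. As $g$ commutes with $r$, this tensor structure is compatible with the associator and braiding of $\mathcal C^g$. So is the one defined by $e^g$. Hence $(\mathrm{id},j)$ is a monoidal autoequivalence of $\mathcal C^g$.

*Step 2.* The rotation $f\mapsto f\circ c\circ(\theta\otimes\mathrm{id})$ of morphisms $X\otimes Y\to\mathbf 1$ is the same in both categories. Indeed, by (W2), $g$ multiplies $\theta$ by $\exp((t^2-1)N)$ and the braiding $c$ by
$$\exp\big(\tfrac12(t^2-1)(N_{X\otimes Y}-N_X-N_Y)\big).$$
On a morphism to $\mathbf 1$ we have $N_{X\otimes Y}=0$ and $N_X=N_Y$, so these factors cancel.

In a ribbon category, rotation takes nested evaluations to nested evaluations. It follows that we also have $e^g_{X,Y}=e_{X,Y}\circ(j_{Y^*,X^*}\otimes\mathrm{id})$, and hence
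$$e^g_{X,Y}\circ(j_{Y^*,X^*}\otimes\mathrm{id})=e^g_{X,Y}\circ(\mathrm{id}\otimes j_{X,Y}).\tag{B.1}$$

*Step 3.* Define a natural automorphism $a$ by $\mathrm{ev}_X\circ j_{X^*,X}=\mathrm{ev}_X\circ(\mathrm{id}\otimes a_X)$. A monoidal functor preserves the nesting of evaluations. So Step 1 gives
$$e^g_{X,Y}\circ\big(\mathrm{id}\otimes(a_X\otimes a_Y)\big)=e^g_{X,Y}\circ\big(j_{Y^*,X^*}\otimes a_{X\otimes Y}\,j_{X,Y}\big).$$
By (B.1) this says that $j_{X,Y}^2=a_{X\otimes Y}^{-1}(a_X\otimes a_Y)$.

*Step 4.* At $t=1$ we have $a=1$ and $j=1$. Let $b$ be the square root of $a$ in $\operatorname{End}(\mathrm{id})[[t-1]]$ with constant term $1$. It is algebraic over $\mathbb C(t)$, and we choose $K$ to contain its coefficients. Square roots with constant term $1$ are unique, so
$$j_{X,Y}=b_{X\otimes Y}^{-1}(b_X\otimes b_Y).$$
Put $v=b^{-1}$ and $\mathrm{ev}'_X=\mathrm{ev}_X\circ(\mathrm{id}\otimes v_X)$. Nesting two of these in $\mathcal C^g$ gives $e_{X,Y}\circ(\mathrm{id}\otimes v_{X\otimes Y})$. The formula for longer words follows by induction.

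The coevaluation belonging to $\mathrm{ev}'_X$ is dinatural in $X$, so it equals $(v'_X\otimes\mathrm{id})\circ\mathrm{coev}_X$ for a natural automorphism $v'$. Since a coevaluation is determined by its evaluation, the formula for nested coevaluations follows. ∎
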